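\documentclass[a4paper, 11pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}

\title[Around the Henkin--Skoda theorem]{Around the Henkin--Skoda theorem \\ on weakly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
On every smoothly bounded pseudoconvex domain in $\C^n$, the Blaschke condition strengthened by a power of a logarithm is sufficient for a principal divisor to be the zero divisor of a function in the Nevanlinna class. A logarithm is needed: the Henkin--Skoda theorem fails on an explicit real algebraic pseudoconvex domain of finite type in $\C^3$.
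\end{abstract}

\tableofcontents

\section{Introduction}

Some basic problems about holomorphic functions of several variables amount to solving the Cauchy--Riemann equations with $L^1$ control up to the boundary. Hilbert space methods do not reach this endpoint directly: Dall'Ara \cite{DA} proved that the Bergman and Szeg\"o projections of a smoothly bounded domain in $\C^n$ are never bounded on $L^1$. The usual substitutes are integral kernels, which have been constructed only under strong geometric hypotheses. The classical test for any such $L^1$ theory is the description of the zero sets of the Nevanlinna class, which we now recall.

Let $D\subset\C^n$ be a bounded domain with smooth boundary, let $\delta$ be the distance to $bD$, and let $\sigma$ denote surface measure. A holomorphic function $f$ is in the \emph{Nevanlinna class} $N(D)$ if
\[
\limsup_{\varepsilon\to0}\int_{\{\delta=\varepsilon\}}\log^+|f|\,d\sigma<\infty
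\]
or, equivalently, if $\log^+|f|$ has a harmonic majorant (see \cite{St}). By Green's formula, the zero divisor $Z$ of a nonzero $f\in N(D)$ satisfies the \emph{Blaschke condition}
\[
(B)\qquad \int_Z\delta<\infty.
\]
Integrals over $Z$ are taken with respect to area, counted with multiplicity. A divisor is \emph{principal} if it is the zero divisor of some holomorphic function. On a pseudoconvex domain with $H^2(D,\Z)=0$, every effective divisor is principal.

The question is \emph{whether, on a pseudoconvex domain, every principal divisor satisfying $(B)$ is the zero divisor of a function in $N(D)$}. We show that the answer is always positive up to a power of a logarithm, and that it is negative as stated, even in finite type. These two results are presented in the next two sections, and the method is described in Section \ref{overview_sec}.

\subsection{The zero set problem on general pseudoconvex domains}

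For strongly pseudoconvex domains the question was answered positively by Henkin \cite{He} and Skoda \cite{Sk}, after Gruman \cite{Gr} had treated divisors of finite area. Their theorem has been extended to complex ellipsoids \cite{BC}, domains of finite type in $\C^2$ \cite{CNS}, convex domains of finite type \cite{BCD, Cu, DM}, lineally convex domains of finite type \cite{CDM}, and certain convex domains of infinite type in $\C^2$ \cite{HKR}. All these proofs use precise kernel estimates adapted to the class at hand. We do not know of an earlier result that comes within an arbitrarily small power of $\delta$ of condition $(B)$ on a general pseudoconvex domain.

Throughout the paper we put $L(s):=\log(10\operatorname{diam}(D)/s)$.

\begin{thm}\label{main_thm}
Let $D\subset\C^n$ be a smoothly bounded pseudoconvex domain, and let $Z$ be a principal divisor in $D$ such that
\[
\int_Z\delta\, L(\delta)^{n+5}<\infty.
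\]
Then $Z$ is the zero divisor of a function $f\in N(D)$. One can choose $f$ so that $\log|f|$ is in the Sobolev space $W^{1,1}(D)$.
\end{thm}

Nothing is assumed about type, convexity, plurisubharmonic defining functions or Stein neighborhoods. The theorem applies, for instance, to worm domains.

\subsection{The zero set problem on domains of finite type}

The results quoted above suggest that the logarithm should disappear on domains of finite type. To our knowledge this has been open in dimension at least three. It is false.

\begin{thm}\label{finite_thm}
Let $n\geq3$, write the points of $\C^n$ as $(z_1,z_2,z',w)$ with $z'\in\C^{n-3}$, and let
\[
D:=\{|z_1|^8+|z_1|^2|z_2|^4+|z_2|^8+|z'|^2+|w|^2<1\}.
\]
Let $\varpi\geq1$ be a nonincreasing function with $\varpi(s)=o(\log(1/s))$ as $s\to0$. Then there is a principal divisor $Z$ in $D$ such that:
\begin{enumerate}
\item[(a)] $\int_Z\delta\,\varpi(\delta)<\infty$, and in particular $Z$ satisfies $(B)$;
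\item[(b)] $Z$ is not the zero divisor of any function in $N(D)$;
\item[(c)] $Z$ is contained in the zero divisor of a nonzero function in $N(D)$.
\end{enumerate}
\end{thm}

In dimension two, the finite type hypothesis of \cite{CNS} cannot be dropped.

\begin{thm}\label{two_thm}
There are a smoothly bounded pseudoconvex complete Reinhardt domain in $\C^2$ and a principal divisor in it that satisfies $(B)$ and properties \emph{(b)} and \emph{(c)} above.
\end{thm}

We add some comments on these statements.
\begin{enumerate}
\item The domain in Theorem \ref{finite_thm} is contractible and pseudoconvex. Its boundary is real analytic, hence of finite type \cite{DF78}. It is a relative of Herbort's example \cite{Her}.
\item By (b) and (c), zero divisors of $N(D)$ cannot be characterized by any condition that passes to smaller divisors. In particular, no other weight in $(B)$ gives a characterization.
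\item For $n\geq 3$, the infimum of the exponents of $L(\delta)$ for which Theorem \ref{main_thm} holds lies between $1$ and $n+5$. We have not determined it.
\end{enumerate}

\subsection{General overview of the paper}\label{overview_sec}

Let $u=\log|f_0|$, where $f_0$ has divisor $Z$. We must correct $u$ by a pluriharmonic function so that its gradient becomes integrable. We first correct each derivative $\partial u/\partial z_j$ by a holomorphic function. This is a $\db$-problem in $L^1$, and we measure its datum in the K\"ahler--Einstein metric of $D$. Of this metric we use little more than the lower bound on its Ricci curvature, which replaces the explicit geometry of earlier work.

Section \ref{setting_sec} therefore introduces an Abstract Setting of complete K\"ahler manifolds with Ricci curvature bounded below. In Section \ref{abstract_sec} we prove the $L^1$ estimate that we need in that setting. As in \cite{DA}, peak functions take the place of kernels. Here they are plurisubharmonic weights, obtained from an extremal problem. Section \ref{ke_sec} contains two lemmas showing that the hypothesis of Theorem \ref{main_thm} controls the datum; this is the only place where logarithms are lost. In Section \ref{zero_sec} we pass from the derivatives of $u$ to $u$ itself. Section \ref{counter_sec}, which is elementary and can be read independently, contains the counterexamples.

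\section{The Abstract Setting}\label{setting_sec}

Let $(X,\omega)$ be a \emph{connected complete} K\"ahler manifold of dimension $n$, and assume that
\begin{equation}\label{setting}
\omega=\ddb\kappa\quad\text{for a smooth function }\kappa,\qquad \Ric(\omega)\geq-\omega.
\end{equation}
These conditions are preserved if $\kappa$ is multiplied by a constant larger than $1$. We write $dV=\omega^n/n!$, $\Delta=\operatorname{tr}_\omega\ddb$, $B(x,r)$ for geodesic balls, and $b(x):=\Vol B(x,1)$. If $\varphi$ is $1$-Lipschitz, then $|\db\varphi|_\omega\leq1$. In this section and the next, $C$ denotes constants depending only on $n$ and on the parameters shown as subscripts.

\begin{dfn}
Let $t\geq0$. A function $v\geq0$ on $X$ is $t$-admissible if $\log v+t\kappa$ is plurisubharmonic.
\end{dfn}

Positive constants are $t$-admissible, and so are sums of $t$-admissible functions. If $v$ is $t$-admissible, then $v^\theta$ is $\theta t$-admissible for $\theta>0$, and $\Delta v\geq-ntv$.

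We use the following standard consequences of the Ricci bound \cite{CY75, LY, SC}.
\begin{enumerate}
\item[(R1)] If $r'\leq r\leq R$, then $\Vol B(x,r)\leq C_R(r/r')^{2n}\Vol B(x,r')$ and $\Vol B(x,r)\leq C_R$. There is $K=K(n)\geq1$ such that
\[
b(x)\leq Ce^{K\dist(x,y)}b(y),\qquad \int_Xe^{-K\dist(x,\cdot)}dV\leq Cb(x).
\]
\item[(R2)] If $v$ is $t$-admissible, then $v(x)\leq C_t\,b(x)^{-1}\int_{B(x,1)}v\,dV$.
\item[(R3)] If $\varphi>0$ is superharmonic on $B(x,2R)$, its average over $B(x,R)$ is at most $C_R\inf_{B(x,R)}\varphi$. If $\varphi>0$ is harmonic on $B(x,1)$, then $|d\varphi(x)|\leq C\varphi(x)$. The latter holds on any complete Riemannian manifold with the same Ricci bound, with $C$ depending on the dimension.
\item[(R4)] The kernel of $e^{\tau\Delta}$ satisfies $p_\tau(y,y)\leq Ce^{C\tau}/\Vol B(y,\sqrt\tau)$.
\end{enumerate}

We also need $L^2$ estimates. The second part of the next lemma is an Agmon-type variant of the first; see \cite{Del} for related results.

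\begin{lem}\label{L2_lem}
Let $\gamma>0$ and $\ddb\psi\geq(1+\gamma)\omega$ in the sense of currents.
\begin{enumerate}
\item[i)] If $q\geq1$ and $f$ is a $\db$-closed $(0,q)$-form in $L^2(e^{-\psi}dV)$, then $f=\db u$ with $\int|u|_\omega^2e^{-\psi}dV\leq\gamma^{-1}\int|f|_\omega^2e^{-\psi}dV$.
\item[ii)] Suppose that $\psi$ is continuous outside a proper analytic subset, and that $w$ is $\sqrt\gamma$-Lipschitz. For $q=1$, statement \emph{i)} holds with weight $e^{w-\psi}$ and constant $4/\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\ddb\psi+\Ric(\omega)\geq\gamma\omega$, part i) is Demailly's form of H\"ormander's theorem \cite[Th\'eor\`eme 5.1]{De}.

In part ii), $\db$ is closed and densely defined on $L^2(e^{-\psi}dV)$. By i) for $q=1,2$, we have $\gamma\|\alpha\|^2\leq\|\db\alpha\|^2+\|\db^*\alpha\|^2$ for $(0,1)$-forms in both domains. The conjugated complex $\db_w:=e^{w/2}\db e^{-w/2}=\db-\frac12\db w\wedge$ is a bounded perturbation of $\db$. Exterior and interior multiplication by a $(0,1)$-form $\vartheta$ satisfy $|\vartheta\wedge\alpha|^2+|\vartheta\lrcorner\,\alpha|^2=|\vartheta|^2|\alpha|^2$. Hence $\frac\gamma4\|\alpha\|^2\leq\|\db_w\alpha\|^2+\|\db_w^*\alpha\|^2$. The usual duality argument then solves $\db_w(e^{w/2}u)=e^{w/2}f$ with the stated bound.
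\end{proof}

\section{A general $L^1$ existence result}\label{abstract_sec}

Let $X$, $\omega$ and $\kappa$ be as in Section \ref{setting_sec}. The tool we need is the following. For $L^1$ estimates with subharmonic weights in one variable, see \cite{Be92}.

\begin{thm}\label{L1_thm}
Let $f$ be a $\db$-closed $(0,1)$-current with measure coefficients such that $|f|_\omega e^{-\kappa}dV$ has finite mass. Then there is a function $u$ with $\db u=f$ and
\[
\int_X|u|e^{-\kappa}dV\leq C\int_X|f|_\omega e^{-\kappa}dV.
\]
\end{thm}

We derive it from the existence of admissible functions that peak on a given ball. Fix $x\in X$, and put $B:=B(x,2)$, $d:=\dist(\cdot,B)$ and $\beta_t:=\frac12\sqrt{t-1}$.

\begin{thm}\label{peak_thm}
For every $t>1$ there is a $t$-admissible function $W$ such that $W\geq1$ on $B$ and $\int_XWe^{\beta_td}dV\leq C_t\,b(x)$.
\end{thm}

Sections \ref{extremal_sec} and \ref{concave_sec} study an extremal problem, Section \ref{peak_sec} deduces Theorem \ref{peak_thm}, and Section \ref{L1_sec} proves Theorem \ref{L1_thm}.

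\subsection{An extremal problem}\label{extremal_sec}

Fix a finitely supported probability measure $\nu_0$ on $B$. The letter $A$ denotes constants that may depend on $X$, on $\nu_0$ and on other choices; none of them enters the final estimates. For $v\geq0$ set
\[
Q(v;t,\beta):=\log\frac{\int_Xv^te^{\beta d}dV}{\int v^td\nu_0},
\]
with $Q=+\infty$ if the denominator vanishes. For $M\in\{2,4,8,\dots\}$ and $s$ holomorphic, $s\not\equiv0$, the function $v_s:=|s|^{2/M}e^{-\kappa}$ is $1$-admissible. On the convex region $\mathcal R:=\{(t,\beta)\colon t>1+\beta^2\}$ define
\[
Y_M(t,\beta):=\inf_sQ(v_s;t,\beta),\qquad Y:=\inf_MY_M.
\]
Replacing $s$ by $s^2$ shows that $Y_M$ decreases with $M$. Clearly $Y$ is nondecreasing in $\beta$. Problems of this kind define Tsuji's supercanonical metric and the $p$-Bergman kernels \cite{Ts, BD, ChY}.

Near each point of the support of $\nu_0$, the function $\kappa$ is pluriharmonic up to a quadratic error. The sub-mean value inequality on coordinate balls of radius comparable to $t^{-1/2}$ therefore gives
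\begin{equation}\label{lower}
Y(t,\beta)\geq-n\log t-A\qquad\text{on }\mathcal R.
\end{equation}
The use of H\"older's inequality in the next proof follows \cite{BP}.

\begin{lem}\label{approx_lem}
Let $v$ be either $1$ or one of the functions $v_s$. If $1\leq t<t'$ and $(t',\beta)\in\mathcal R$, then $Y(t',\beta)\leq Q(v;t,\beta)$. In particular, $Y$ is nonincreasing in $t$.
\end{lem}

\begin{proof}
We may assume $Q(v;t,\beta)<\infty$. Put $\theta:=t/t'<1$, and let $z_i$ be the points of the support of $\nu_0$ where $v>0$. Given $\varepsilon>0$, take disjoint small coordinate balls in $B$ around the $z_i$, on which $\kappa+\theta\log v$ oscillates by at most $\varepsilon$. Let $\chi_i$ be cutoffs in these balls, equal to $1$ near $z_i$. Set
\begin{align*}
s_0&:=\sum_i\chi_i\exp\Big(\frac M2(\kappa+\theta\log v)(z_i)\Big),\\
\psi&:=M\kappa+\theta(M-t')\log v+n\sum_i\chi_i\log|z-z_i|^2.
\end{align*}
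Then $\ddb\psi\geq((1-\theta)M-A)\omega$, with $A$ independent of $M$. For large $M$, Lemma \ref{L2_lem} solves $\db u=\db s_0$ with weight $e^{\beta d-\psi}$, and the poles of the weight force $u(z_i)=0$. Thus $\tilde s:=s_0-u$ is holomorphic, $v_{\tilde s}(z_i)=v(z_i)^\theta$, and
\[
\int_Xv_{\tilde s}^M\,v^{-\theta(M-t')}e^{\beta d}dV\leq Ae^{\varepsilon M}.
\]
It follows that $\int v_{\tilde s}^{t'}d\nu_0\geq\int v^td\nu_0$. By H\"older's inequality,
\[
\int_Xv_{\tilde s}^{t'}e^{\beta d}dV\leq(Ae^{\varepsilon M})^{t'/M}\Big(\int_Xv^te^{\beta d}dV\Big)^{1-t'/M}.
\]
Let $M\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\subsection{Semiconcavity}\label{concave_sec}

The next proposition is the heart of the section. The second variation in its proof is related to Berndtsson's curvature computation \cite{Be09}. A real variable analogue of the conclusion is the bound on the variance of the information content of a log-concave density \cite{FMW}.

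\begin{prop}\label{concave_prop}
The function $Y$ is finite on $\mathcal R$. Along any line with direction $(\dot t,\dot\beta)$ it satisfies, in the sense of distributions,
\begin{equation}\label{concave}
Y''\leq\frac8{t-1}\Big(\frac{2n+1}{t}\,\dot t^2+\dot\beta^2\Big).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{lower}, it suffices to prove this for $Y_M$ on $\mathcal R_M:=\mathcal R\cap\{t<M/2\}$, for all large $M$. By (R1) and Lemma \ref{approx_lem} with $v=1$, we may assume that $Y_M$ is finite at the point $(K^2+2,-K)\in\mathcal R_M$.

\emph{Step 1: minimizers.} Normalize competitors by $\int v_s^td\nu_0=1$. Montel's theorem and Fatou's lemma show that $Y_M$ is lower semicontinuous, and that the infimum is attained wherever it is finite. Fix such a point $(t,\beta)\in\mathcal R_M$ and a minimizer $s$. Put $v:=v_s$ and $p:=2t/M<1$. Let $\mu$ and $\nu$ be the probability measures proportional to $v^te^{\beta d}dV$ and $v^t\nu_0$. Let $\mathcal H$ be the space of $g\in L^2(\mu)$ such that $sg$ is holomorphic.

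We have $v^t=|s|^2e^{-\psi}$, where $\psi=t\kappa+(1-\frac p2)\log|s|^2$ and $\ddb\psi\geq t\omega$. Let $\varphi\in L^2(\mu)$ be such that $s\varphi\in W^{1,2}_{\rm loc}$, and let $w$ be bounded with Lipschitz constant at most $\sqrt{t-1}-|\beta|$. Lemma \ref{L2_lem}, applied to $\db(s\varphi)$, gives $g\in\mathcal H$ with
\begin{equation}\label{poincare}
\int|\varphi-g|^2e^wd\mu\leq\frac4{t-1}\int|\db\varphi|^2_\omega\, e^wd\mu.
\end{equation}

\emph{Step 2: first variation.} For $y\in\C$ and $0<q\leq1$,
\begin{equation}\label{taylor}
\big||1+y|^q-1\big|\leq|y|,\qquad\big||1+y|^q-1-q\re y\big|\leq C|y|^2.
\end{equation}
If $g\in\mathcal H$, the competitor $s(1+\zeta g)$ therefore satisfies
\[
Q(v_{s(1+\zeta g)};t,\beta)\leq Q(v;t,\beta)+p\re\Big(\zeta\int g\,d\mu-\zeta\int g\,d\nu\Big)+O(|\zeta|^2).
\]
Since $\zeta\in\C$ is arbitrary, minimality gives
\begin{equation}\label{first}
\int g\,d\mu=\int g\,d\nu\qquad\forall g\in\mathcal H.
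\end{equation}

\emph{Step 3: exponential integrability.} Let $\rho:=e^{\varepsilon\min(d,R)}$ with $\varepsilon$ small, and put $N:=\int\rho\,d\mu$. By \eqref{poincare} with $\varphi=\rho$ and $w=-\log\rho$, there is $g\in\mathcal H$ with $\int|\rho-g|^2\rho^{-1}d\mu\leq N/4$. Hence $\int|\rho-g|\,d\mu\leq N/2$ and $\int|g|^2\rho^{-1}d\mu\leq4N$. Near the finite support of $\nu$, the function $g$ is holomorphic, $\rho=1$, and $\mu$ has positive density. So $|\int g\,d\nu|\leq A\sqrt N$, with $A$ independent of $R$. By \eqref{first}, $N\leq N/2+A\sqrt N$. Letting $R\to\infty$, we get $e^{\varepsilon d}\in L^1(\mu)$.

By (R1) and (R2), $v\leq Ae^{Ad}$. H\"older's inequality and (R1) give, for small $\varepsilon'$,
\[
\int_X v^{t-\varepsilon'}e^{\beta d}dV\leq\Big(\int_X v^te^{(\beta+\varepsilon)d}dV\Big)^{1-\frac{\varepsilon'}t}\Big(\int_X e^{(\beta-\varepsilon\frac{t-\varepsilon'}{\varepsilon'})d}dV\Big)^{\frac{\varepsilon'}t}<\infty.
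\]
Thus a small multiple of $d+|\log v|$ is exponentially integrable with respect to $\mu$. In particular, $Q(v;\cdot,\cdot)$ is finite and continuous near $(t,\beta)$. So the set $\{Y_M<\infty\}$ is open in $\mathcal R_M$, and $Y_M$ is continuous on it.

\emph{Step 4: a gradient bound.} The smooth function $v_\varepsilon:=(v^M+\varepsilon)^{1/M}$ is $1$-admissible, so $\Delta\log v_\varepsilon\geq-n$. Multiply by $\chi^2v_\varepsilon^te^{\beta d}$, with $\chi$ a compactly supported Lipschitz cutoff, and integrate by parts. Let $\varepsilon\to0$, and then $\chi\to1$ with $\sup|d\chi|\to0$. We find that $G:=\int|\db\log v|^2_\omega d\mu$ is finite and that $tG\leq n+|\beta|\sqrt G$. Since $\beta^2<t$,
\begin{equation}\label{gradient}
\int|\db\log v|^2_\omega\,d\mu\leq\frac{2n+1}t.
\end{equation}

\emph{Step 5: second variation.} Let $\varphi:=\dot t\log v+\dot\beta d$, and let $\Theta$ be the right-hand side of \eqref{concave}. By \eqref{poincare} and \eqref{gradient}, there is $g\in\mathcal H$ with $\int|\varphi+pg|^2d\mu\leq\Theta$. For small $\zeta\in\C$ put $\xi:=\re\zeta$, $\dot p:=2\dot t/M$, $q:=p+\xi\dot p$, and $y(\xi):=Y_M(t+\xi\dot t,\beta+\xi\dot\beta)$. The competitor $s(1+\zeta g)$, together with Jensen's inequality for $\nu$, gives
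\begin{equation}\label{second}
y(\xi)-y(0)\leq\int\big(e^{\xi\varphi}|1+\zeta g|^q-1\big)d\mu-\int\big(\xi\dot t\log v+q\log|1+\zeta g|\big)d\nu.
\end{equation}
We average over the circle $|\zeta|=\varepsilon$. At almost every point,
\[
\xi\varphi+q\log|1+\zeta g|=\re\big(\zeta(\varphi+pg)\big)+\dot p\,\xi\re(\zeta g)-\frac p2\re(\zeta^2g^2)+O(\varepsilon^3).
\]
By \eqref{taylor} and Step 3, the function $|e^{\xi\varphi}|1+\zeta g|^q-1-\re(\zeta(\varphi+pg))|$ is at most $\varepsilon^2$ times a fixed element of $L^1(\mu)$. By dominated convergence, the two integrals in \eqref{second} have averages
\[
\frac{\varepsilon^2}4\int|\varphi+pg|^2d\mu+\frac{\dot p\,\varepsilon^2}2\re\int g\,d\mu+o(\varepsilon^2)\quad\text{and}\quad\frac{\dot p\,\varepsilon^2}2\re\int g\,d\nu+o(\varepsilon^2).
\]
The terms containing $\dot p$ cancel by \eqref{first}. Therefore
\[
\frac1{2\pi}\int_0^{2\pi}y(\varepsilon\cos\vartheta)\,d\vartheta\leq y(0)+\frac{\varepsilon^2}4\Theta+o(\varepsilon^2).
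\]
This holds at every point where $Y_M$ is finite. By continuity and the minimum principle, \eqref{concave} holds for $Y_M$ on every segment contained in $\{Y_M<\infty\}$.

Finally, a function on a bounded interval whose second derivative is bounded above is itself bounded above. By lower semicontinuity, $Y_M$ is then finite at those endpoints of such a segment that lie in $\mathcal R_M$. Since $\{Y_M<\infty\}$ is open and nonempty and $\mathcal R_M$ is convex, the two sets coincide.
\end{proof}

\subsection{Proof of Theorem \ref{peak_thm}}\label{peak_sec}

Fix $\beta$. By \eqref{concave}, the function $Y(t,\beta)+8(2n+1)\log(t-1)$ is concave in $t$. By \eqref{lower} it is bounded below as $t\to\infty$, so it is nondecreasing. With Lemma \ref{approx_lem}, this gives
\begin{equation}\label{doubling}
0\leq Y(t,\beta)-Y(t',\beta)\leq C\log\frac{t'-1}{t-1}\qquad(1+\beta^2<t\leq t').
\end{equation}

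Let $\osc(t):=Y(t,\beta_t)-Y(t,-\beta_t)$. Define $t'$ by $t'-1=9(t-1)$, so that $\beta_{t'}=3\beta_t$. The midpoint of $[-\beta_{t'},\beta_t]$ is $-\beta_t$. Using first \eqref{doubling}, and then \eqref{concave} and monotonicity in $\beta$, we obtain
\begin{align*}
\osc(t)&\leq Y(t',\beta_t)-Y(t',-\beta_t)+C\\
&\leq\tfrac12\big(Y(t',\beta_t)-Y(t',-\beta_{t'})\big)+C\leq\tfrac12\osc(t')+C.
\end{align*}
On the other hand, for $t\geq2$, \eqref{concave} and \eqref{lower} give
\[
\osc(t)\leq2Y(t,0)-2Y(t,-\beta_t)+C\leq2Y(2,0)+2n\log t+A.
\]
Iterating the previous inequality, we conclude that $\osc(t)\leq C$ for all $t>1$.

Now let $T:=\max(t,1+4K^2)$, so that $\beta_T\geq K$. By \eqref{doubling}, the bound on $\osc(T)$, Lemma \ref{approx_lem} with $v=1$, and (R1),
\[
Y(t,\beta_t)\leq Y(T,\beta_T)+C_t\leq Y(T,-\beta_T)+C_t\leq\log b(x)+C_t.
\]

The last bound does not depend on $\nu_0$. Let $\mathcal C$ be the convex set of continuous $t$-admissible functions $W$ with $\int We^{\beta_td}dV\leq C_tb(x)$, where $C_t$ is large enough. We have shown that for every probability measure $\nu_0$ on a finite set $F\subset B$, some $W\in\mathcal C$ has $\int Wd\nu_0\geq2$. By separation of convex sets in $\R^F$, some $W_F\in\mathcal C$ satisfies $W_F\geq1$ on $F$.

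Let $F$ increase to a dense subset of $B$. By (R2), the plurisubharmonic functions $\log W_F+t\kappa$ are locally uniformly bounded above. They do not tend to $-\infty$, so a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function $\log W+t\kappa$. At every point $W\geq\limsup W_F$, so $W\geq1$ on $B$ by upper semicontinuity. Fatou's lemma gives the integral bound. \qed

\begin{cor}\label{peak_cor}
There are $a\in(0,1)$ and $R_0\geq2$, depending only on $n$, such that for every $x\in X$ there exist:
\begin{enumerate}
\item[i)] a $(1-a)$-admissible function $V_x$ with $V_x\geq1$ on $B(x,2)$ and $\int_XV_x\,dV\leq Cb(x)$;
\item[ii)] a function $\phi_x$ such that $\phi_x+\kappa$ is plurisubharmonic, $\phi_x\geq0$ on $B(x,2)$, and $\phi_x\leq-2$ outside $B(x,R_0)$.
\end{enumerate}
\end{cor}

\begin{proof}
For i), take $t=1+a$, $\theta=\frac{1-a}{1+a}$ and $V_x=W^\theta$. By H\"older's inequality,
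\[
\int_XV_x\,dV\leq\Big(\int_XWe^{\beta_td}dV\Big)^\theta\Big(\int_Xe^{-\frac{1-a}{4\sqrt a}d}dV\Big)^{1-\theta}.
\]
It suffices to choose $a$ so that $\frac{1-a}{4\sqrt a}\geq K$. For ii), take $t$ with $\beta_t=2K$. By (R1) and (R2), $W\leq Ce^{-Kd}$, and $\phi_x:=t^{-1}\log W$ works.
\end{proof}

\subsection{Proof of Theorem \ref{L1_thm}}\label{L1_sec}

In this section all forms carry the pointwise norm $|\cdot|:=|\cdot|_\omega e^{-\kappa}$. In other words, they take values in a line bundle of curvature $2\omega$. Let $\mathcal D:=\db+\db^*$, which is self-adjoint by completeness, and let $\Box:=\mathcal D^2$. We smooth $f$ by the method of \cite{CGT}.

\begin{lem}\label{kernel_lem}
Let $\Phi$ be a Schwartz function whose Fourier transform is supported in $[-1,1]$, and let $0<r\leq1$. The kernel $k(z,y)$ of $\Phi(r\mathcal D)$ is smooth, vanishes for $\dist(z,y)>r$, and satisfies
\[
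\int_X|k(z,y)|^2dV(z)\leq\frac{C_\Phi}{\Vol B(y,r)},\qquad\int_X|k(z,y)|\,dV(z)\leq C_\Phi.
\]
\end{lem}

\begin{proof}
Smoothness follows from ellipticity, and the support property from finite propagation speed. On $(0,q)$-forms the Weitzenb\"ock formula reads $2\Box=\nabla^*\nabla+2(2q-n)+\Ric_q$, where $\Ric_q$ is the Ricci curvature acting as a derivation. The term of order zero is at least $-C$. Hence the kernel of $e^{-\tau\Box}$ is dominated by $e^{C\tau}p_\tau$ \cite{HSU}. Take $C'$ large and write
\[
(C'+r^2\Box)^{-n}=\frac1{(n-1)!}\int_0^\infty\tau^{n-1}e^{-C'\tau}e^{-\tau r^2\Box}d\tau.
\]
By (R1) and (R4), the kernel of this operator has $L^2$ norm in $z$ at most $C(\Vol B(y,r))^{-1/2}$. The first bound follows, because $\Phi(\xi)(C'+\xi^2)^n$ is bounded. The second follows by the Cauchy--Schwarz inequality.
\end{proof}

Fix an even real $\Phi$ as in the lemma with $\Phi(0)=1$, and let $S:=\Phi(\mathcal D)$, with kernel $k$. The odd function $\Psi(\xi):=(\Phi(\xi/2)-\Phi(\xi))/\xi$ also satisfies the hypotheses of the lemma, and
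\[
\frac{1-\Phi(\xi)}\xi=\sum_{j\geq0}2^{-j}\Psi(2^{-j}\xi).
\]
Let $T:=\db^*\Box^{-1}(I-S)$ be the part of $\sum_j2^{-j}\Psi(2^{-j}\mathcal D)$ that lowers degrees. By the lemma, $T$ maps finite measures to $L^1$ with norm at most $C$. We have $I-S=\db T+T\db$ and $\db S=S\db$. These identities extend to currents by duality, since $S$, $T$ and their adjoints preserve test forms. Thus
\[
f=Sf+\db Tf,\qquad\db Sf=0.
\]

It remains to solve $\db u'=Sf$. Let $m$ be the measure $|f|\,dV$, which we may assume to be nonzero. Take a maximal $1$-separated set $\{x_j\}$ and a Borel partition of $X$ into sets $E_j\subset B(x_j,1)$. Put
\[
W:=\sum_j\frac{m(E_j)}{b(x_j)}V_{x_j}.
\]
The series converges locally uniformly by (R2). So $W$ is $(1-a)$-admissible, and $\int W\,dV\leq Cm(X)$. By the Cauchy--Schwarz inequality and (R1),
\begin{align*}
|Sf(z)|^2&\leq\int_{\dist(y,z)\leq1}\frac{dm(y)}{b(y)}\int_X|k(z,y)|^2b(y)\,dm(y)\\
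&\leq CW(z)\int_X|k(z,y)|^2b(y)\,dm(y).
\end{align*}
Hence $\int|Sf|^2W^{-1}dV\leq Cm(X)$. Lemma \ref{L2_lem}, with $\psi=2\kappa+\log W$ and $\gamma=a$, gives $u'$ with $\int|u'|^2W^{-1}dV\leq Cm(X)$. Then $\int|u'|\,dV\leq Cm(X)$ by the Cauchy--Schwarz inequality, and $u:=Tf+u'$ is the desired solution. \qed

\section{Two lemmas about the K\"ahler--Einstein metric}\label{ke_sec}

In this section and the next, $D\subset\C^n$ is a smoothly bounded pseudoconvex domain, and the constants implicit in $\lesssim$ and $\approx$ may depend on $D$. We write $\lambda$ for Lebesgue measure and $\omega_0:=\ddb|z|^2$. The symbols $\nabla$ and $\Delta_0$ denote the Euclidean gradient and Laplacian.

Fix balls $U_1,\dots,U_J$ covering $bD$, real unit vectors $N_1,\dots,N_J$, and $s_0>0$ such that
\begin{equation}\label{charts}
z+sN_j\in D\quad\text{and}\quad\frac d{ds}\delta(z+sN_j)\geq\frac12\qquad(z\in U_j\cap D,\ 0\leq s\leq s_0).
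\end{equation}
Add an open set $U_0\Subset D$ to cover $\overline D$. Let $\chi_j\in C_c^\infty(U_j)$ be a partition of unity near $\overline D$.

By \cite{CY80, MY}, $D$ carries a complete K\"ahler metric $\omega$ with $\Ric(\omega)=-\omega$. With $\kappa:=\log(dV/d\lambda)$ we are in the Abstract Setting, and $e^{-\kappa}dV=d\lambda$. We claim that
\begin{equation}\label{ke}
\omega_0\lesssim\omega\lesssim\delta^{-2n}\omega_0,\qquad|\db\kappa|_\omega\lesssim L(\delta).
\end{equation}
The first inequality is (R3) applied to the coordinates, which are bounded and harmonic for $\omega$. It implies that $\kappa$ is bounded below. The maximum principle, comparing $\kappa$ with the potential of an inscribed ball, gives $e^\kappa\lesssim\delta^{-2n}$, and the second inequality follows. Finally, $\Delta\kappa=n$. So, for suitable constants $c,c'$, the function $\kappa(z)-cs^2+c'$ is harmonic on the Riemannian product $D\times\R$ and positive for $|s|\leq1$. Now (R3) gives the last inequality.

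The function $\log\delta$ need not be Lipschitz for $\omega$ with a uniform constant. The first lemma repairs this at a logarithmic cost. Its proof uses an inequality of Chern--Levine--Nirenberg type.

\begin{lem}\label{harnack_lem}
There is a positive function $\eta$ on $D$ such that $\log\eta$ is Lipschitz for $\omega$ and
\[
\delta L(\delta)^{-(n+1)}\lesssim\eta\leq\delta.
\]
\end{lem}

\begin{proof}
Let $\alpha:=n/(n+1)$ and $R_1:=R_0+1$. By \cite{DF77}, near each boundary point there is a smooth defining function $\rho$ such that $-(-\rho)^\alpha$ is plurisubharmonic on the side of $D$. In this proof we replace $\omega$ by a large constant multiple. By \eqref{ke}, we may then assume that all geodesic balls of radius $2R_1$ have small Euclidean diameter. Each such ball therefore carries a smooth function $\varrho\approx\delta^\alpha$ with $\ddb\varrho\leq0$, with uniform constants. (Away from the boundary we take $\varrho$ constant.)

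Fix $x\in D$, and let $r:=c\,\delta(x)^{n+1}$. By \eqref{ke}, for small $c$ the Euclidean ball $P$ of center $x$ and radius $r$ lies in $B(x,2)$, and $\delta\approx\delta(x)$ on $P$. Define
\[
G(z):=\frac{\log(1+|z-x|^2/r^2)}{\log(1+\operatorname{diam}(D)^2/r^2)},\qquad\Gamma:=\max(\phi_x+G+1,0).
\]
Here $\phi_x$ is given by Corollary \ref{peak_cor}. Since $0\leq G\leq1$, the function $\Gamma$ is bounded, nonnegative, and zero outside $B(x,R_0)$. Moreover $\omega_\Gamma:=\omega+\ddb\Gamma$ is positive, and $\omega_\Gamma\geq\ddb G$ on $P$. Integration by parts \cite{BT} gives
\[
\int\varrho\,(\omega_\Gamma^n-\omega^n)=\int\Gamma\,\ddb\varrho\wedge\sum_{k=0}^{n-1}\omega_\Gamma^k\wedge\omega^{n-1-k}\leq0.
\]
Since $\int_P(\ddb G)^n\approx L(\delta(x))^{-n}$, we deduce from (R1) and (R3) that
\begin{equation}\label{cln}
\delta(x)^\alpha L(\delta(x))^{-n}\lesssim\int_{B(x,R_1)}\varrho\,\omega^n\lesssim\inf_{B(x,R_1)}\delta^\alpha.
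\end{equation}

Let $\eta_0(x):=\inf_{B(x,1)}\delta$. By \eqref{cln}, $\eta_0\gtrsim\delta L(\delta)^{-(n+1)}$. By (R1) and (R3), the average of $\delta^\alpha$ over $B(x,1)$ is $\lesssim\inf_{B(x,R_1)}\delta^\alpha$. So $\eta_0(x)\lesssim\eta_0(y)$ whenever $\dist(x,y)\leq1$. Chaining this inequality, we find a constant $A$ such that $\eta_0(x)\leq e^{A(\dist(x,y)+1)}\delta(y)$ for all $x,y$. The function $\eta(x):=\inf_y\delta(y)e^{A\dist(x,y)}$ has the required properties.
\end{proof}

The second lemma plays the role of Malliavin's estimate \cite{Ma} for the tangential components of a positive current, and of its nonisotropic version in \cite{BCD}. For $\xi\in\C^n$ we write $\xi u:=\sum_j\xi_j\,\partial u/\partial z_j$. If $u$ is smooth and plurisubharmonic and $|\xi|\leq1$, the Cauchy--Schwarz inequality for the complex Hessian gives
\begin{equation}\label{cs}
|\db(\xi u)|^2_\omega\leq\Delta u\cdot\Delta_0u.
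\end{equation}
For general plurisubharmonic $u$, the same inequality holds for the densities with respect to the measure $\Delta_0u\,d\lambda$.

\begin{lem}\label{malliavin_lem}
If $u$ is plurisubharmonic on $D$ and $\int_D\delta L(\delta)^2\,\Delta_0u\,d\lambda<\infty$, then
\[
\int_D\frac{\Delta u}{\delta L(\delta)^{n+5}}\,d\lambda<\infty.
\]
\end{lem}

\begin{proof}
Put $\ell:=L(\eta)\approx L(\delta)$ and $\Omega:=e^{-\kappa}\eta^{-1}\ell^{-(n+5)}$. Put also $g(s):=s^{-1}L(s)^{-2}$, which is integrable at $0$. By \eqref{ke} and Lemma \ref{harnack_lem},
\begin{equation}\label{weight}
|\db\log\Omega|_\omega\lesssim\ell,\qquad\frac{d\lambda}{\delta L(\delta)^{n+5}}\lesssim\Omega\,dV,\qquad\ell^2\Omega\,dV\lesssim g(\delta)\,d\lambda.
\end{equation}

Fix $j\geq1$ and write $N:=N_j$. Let $\chi$ be the product of $\chi_j$ and a cutoff with values in $[0,1]$ that is compactly supported in $D$ and $1$-Lipschitz for $\omega$. By \eqref{ke}, $|\db\chi|_\omega\lesssim1$. It suffices to bound $\int\chi^2\Omega\,\Delta u\,dV$ independently of the second factor of $\chi$. Only the values of $u$ on a compact set are involved below, so after mollifying we may assume that $u$ is smooth.

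The translates $u_s:=u(\cdot+sN)$, $0\leq s\leq s_0$, are plurisubharmonic near the support of $\chi$. Set
\[
E(s):=\int\chi^2\Omega\,\Delta u_s\,dV,\qquad F(s):=\int_{\operatorname{supp}\chi}g(\delta)\,\Delta_0u_s\,d\lambda.
\]
We have $\partial_su_s=2\re(\xi u_s)$, where $\xi$ is $N$ regarded as a point of $\C^n$. Integrating by parts, and using \eqref{cs} and \eqref{weight}, we get
\[
|E'(s)|\leq2\int|\db(\xi u_s)|_\omega\,|\db(\chi^2\Omega)|_\omega\,dV\lesssim E(s)^{1/2}F(s)^{1/2}.
\]
Hence, for $0\leq s\leq s_0$,
\[
E(0)\lesssim E(s)+\Big(\int_0^{s_0}F^{1/2}\Big)^2\lesssim E(s)+\int_0^{s_0}\tau L(\tau)^2F(\tau)\,d\tau.
\]
In the last integral substitute $y=z+\tau N$. By \eqref{charts}, $\tau\leq2\delta(y)$, and the integral of $g(\delta(y-\tau N))$ in $\tau$ is bounded. So this term is $\lesssim\int_D\delta L(\delta)^2\Delta_0u\,d\lambda$.

Finally, integration by parts gives $E(s)\lesssim\int_{\operatorname{supp}\chi}|\nabla u_s|\,g(\delta)\,d\lambda$. By the same substitution, the average of $E$ over $[s_0/2,s_0]$ is $\lesssim\int_{\{\delta\geq s_0/4\}}|\nabla u|\,d\lambda$. This is finite, because plurisubharmonic functions are locally in $W^{1,1}$.
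\end{proof}

\section{Zero sets on pseudoconvex domains}\label{zero_sec}

We prove Theorem \ref{main_thm} in the following more general form.

\begin{thm}\label{psh_thm}
If $u$ is plurisubharmonic on $D$ and $\int_D\delta L(\delta)^{n+5}\Delta_0u\,d\lambda<\infty$, then there is a holomorphic function $F$ on $D$ such that $u+2\re F\in W^{1,1}(D)$.
\end{thm}

To deduce Theorem \ref{main_thm}, take $u=\log|f_0|$, where $f_0$ has divisor $Z$. Then $\Delta_0u\,d\lambda$ is a constant multiple of the area measure of $Z$. The function $f:=f_0e^{2F}$ has divisor $Z$, and $\log|f|\in W^{1,1}(D)$. The trace inequality holds uniformly on the domains $\{\delta>\varepsilon\}$ for small $\varepsilon$, so $f\in N(D)$.

We first solve the problem in each $U_j$, and then glue. For the gluing we use Kohn's weight $e^{-t|z|^2}$ with $t$ large \cite{Ko}; compare the $L^2$ argument in \cite{Ch}. In the rest of this section, $\|\cdot\|_{E}$ is the norm of $L^1(E,e^{-t|z|^2}d\lambda)$, with $E=D$ if omitted. We put $h:=1/t$. Implicit constants do not depend on $t$. Note that the weight changes by a bounded factor over distances $\lesssim h$.

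\subsection{Local primitives}

Call a family $(v^e)$ of functions, indexed by real directions $e\in\R^{2n}$, \emph{linear} if it depends linearly on $e$. We write $\|v\|$ for the sum of the norms $\|v^e\|$ over the standard basis.

\begin{lem}\label{local_lem}
Let $g\in L^1_{\rm loc}(D)$, and let $(v^e)$ be a linear family in $L^1(D)$ such that every $H^e:=\partial_eg-v^e$ is harmonic. Define $g_0:=g$ on $U_0$, and
\[
g_j:=g+\int_0^hH^{N_j}(\cdot+sN_j)\,ds\quad\text{on }U_j\cap D\qquad(j\geq1).
\]
If $t$ is large, then for every $j\geq0$,
\[
\|g_j\|_{U_j\cap D}+h\|\nabla g_j\|_{U_j\cap D}\lesssim\|g\|_{\{\delta\geq h/8\}}+h\|v\|.
\]
\end{lem}

\begin{proof}
Call the right-hand side $\mathcal N$, and let $e$ be a unit vector. A harmonic function equals its convolution with a radial mollifier. Mollifying at scale $h/8$ and moving the derivative onto the mollifier, we get $h\|H^e\|_{\{\delta\geq h/4\}}\lesssim\mathcal N$. This settles the case $j=0$.

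Let $j\geq1$ and $N:=N_j$. The bound for $g_j$ follows from the identity $g_j=g(\cdot+hN)-\int_0^hv^N(\cdot+sN)\,ds$. For the derivatives,
\[
\partial_eg_j=v^e+H^e(\cdot+hN)+\int_0^h\Xi(\cdot+sN)\,ds,
\]
where $\Xi:=\partial_eH^N-\partial_NH^e=\partial_Nv^e-\partial_ev^N$. The first two terms are already controlled. By \eqref{charts}, the norm of the third is $\lesssim\|\min(\delta,h)\Xi\|$. Since $\Xi$ is harmonic, mollifying at scale $\min(\delta,h)/4$ shows that this is $\lesssim\|v\|$.
\end{proof}

\subsection{The $\db$-equation in $W^{1,1}$}

\begin{lem}\label{gain_lem}
If $f\in L^1(D)$ is a $\db$-closed $(0,1)$-form, then $f=\db g$ with $\|g\|\lesssim t^{-1/2}\|f\|$.
\end{lem}

\begin{proof}
Exhaust $D$ by smoothly bounded strongly pseudoconvex domains $D_k$. By \cite[Theorem 4.4]{CY80}, each $D_k$ carries a complete K\"ahler metric $\omega=\ddb\kappa$ with $e^{-\kappa}dV=e^{-t|z|^2}d\lambda$. Then $\Ric(\omega)=-\omega+t\omega_0$, so we are in the Abstract Setting.

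The function $\tau:=\operatorname{tr}_\omega\omega_0=\sum_j|dz_j|^2_\omega$ is bounded by (R3). Bochner's formula gives $\Delta\tau\geq-\tau+t\tau^2/n$. By the Omori--Yau maximum principle, $\tau\leq n/t$. Therefore $|f|_\omega\leq(n/t)^{1/2}|f|$, and Theorem \ref{L1_thm} gives solutions on the $D_k$ with the required bound. Their differences are holomorphic, so a subsequence converges in $L^1_{\rm loc}(D)$ by Montel's theorem.
\end{proof}

\begin{prop}\label{kohn_prop}
If $f\in W^{1,1}(D)$ is a $\db$-closed $(0,1)$-form, then $f=\db G$ for some $G\in W^{1,1}(D)$.
\end{prop}

\begin{proof}
We use the norm $\|f\|_*:=\|f\|+h\|\nabla f\|$. By Lemma \ref{gain_lem}, we can solve $\db g=f$ and $\db v^e=\partial_ef$, with $(v^e)$ linear and $\|g\|+h\|v\|\lesssim t^{-1/2}\|f\|_*$. The functions $H^e=\partial_eg-v^e$ are holomorphic. So the functions $g_j$ of Lemma \ref{local_lem} satisfy $\db g_j=f$ on $U_j\cap D$. Put $G_1:=\sum_j\chi_jg_j$. The form $f_1:=f-\db G_1=-\sum_jg_j\db\chi_j$ is $\db$-closed, and
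\[
\|G_1\|_*+\|f_1\|_*\lesssim t^{-1/2}\|f\|_*.
\]
Fix $t$ so large that the left-hand side is at most $\frac12\|f\|_*$. Repeat the construction with $f_1$ in place of $f$, and so on, and sum the resulting geometric series.
\end{proof}

\subsection{Proof of Theorem \ref{psh_thm}}

Let $\omega$ be the K\"ahler--Einstein metric of $D$, and let $\xi$ be a unit vector. By \eqref{cs} and Lemma \ref{malliavin_lem},
\[
\Big(\int_D|\db(\xi u)|_\omega\,d\lambda\Big)^2\leq\int_D\frac{\Delta u}{\delta L(\delta)^{n+5}}\,d\lambda\int_D\delta L(\delta)^{n+5}\Delta_0u\,d\lambda<\infty.
\]
By Theorem \ref{L1_thm}, $\xi u$ is the sum of a function in $L^1(D)$ and a holomorphic function. Since $u$ is real, it follows that $\partial_eu=v^e+2\re E^e$, with linear families of functions $v^e\in L^1(D)$ and $E^e$ holomorphic.

Apply Lemma \ref{local_lem} to $g=u$, with a fixed large $t$. Put $F_0:=0$ and $F_j:=\int_0^hE^{N_j}(\cdot+sN_j)\,ds$. These functions are holomorphic, and $u+2\re F_j\in W^{1,1}(U_j\cap D)$.

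By the Cauchy--Riemann equations, $\nabla(F_j-F_k)$ is integrable on $U_j\cap U_k\cap D$. Integrating along short segments in the direction $N_j$, we see that $F_j-F_k$ itself is integrable on $D\cap\operatorname{supp}\chi_j\cap\operatorname{supp}\chi_k$. Hence
\[
f:=\db\Big(\sum_j\chi_jF_j\Big)=\sum_{j,k}\chi_k(F_j-F_k)\,\db\chi_j
\]
is in $W^{1,1}(D)$. Let $G$ be given by Proposition \ref{kohn_prop}. Then $F:=\sum_j\chi_jF_j-G$ is holomorphic, and
\[
u+2\re F=\sum_j\chi_j(u+2\re F_j)-2\re G\in W^{1,1}(D).\qed
\]

\section{Counterexamples on Reinhardt domains}\label{counter_sec}

\subsection{A criterion}

We test $\log|f|$ against characters of the torus, as in the Fourier series method of Rubel and Taylor \cite{RT}.

Let $D$ be a smoothly bounded complete Reinhardt domain with $r\overline D\subset D$ for $r<1$. Let $g_j$ be nonconstant monomials with nonzero coefficients, such that no exponent is an integer multiple of another. Let $m_j$ be positive integers such that $\sum_jm_j|g_j|$ converges locally uniformly in $D$. Choose numbers $c_{j,l}\in[\frac12,1]$ for $1\leq l\leq m_j$, and let $Z$ be the divisor of
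\[
f_0:=\prod_j\prod_{l=1}^{m_j}(1-c_{j,l}\,g_j).
\]
For a generic choice of the $c_{j,l}$, all multiplicities of $Z$ equal one. Define
\begin{align*}
I_j&:=\int_{bD}\log(1+|g_j|^2)\,d\sigma,\\
J_j&:=\min\Big(\int_{bD\cap\{|g_j|\leq1\}}|g_j|\,d\sigma,\ \int_{bD\cap\{|g_j|\geq4\}}|g_j|\,d\sigma\Big).
\end{align*}

\begin{lem}\label{criterion_lem}
In this situation the following hold.
\begin{enumerate}
\item[i)] We have $\int_{\{c_{j,l}g_j=1\}}\delta\lesssim I_j$. If $\sum_jm_jI_j<\infty$, then $Z$ satisfies $(B)$ and is contained in the zero divisor of a nonzero function in $N(D)$.
\item[ii)] If $Z$ is the zero divisor of a function in $N(D)$, then the sequence $m_jJ_j$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Harmonic measure at the origin is invariant under the torus and comparable to $\sigma$. The Green function with pole at the origin is $\gtrsim\delta$. The average of $\log|1-cg_j|$ over a torus orbit is $\log^+|cg_j|$. So Green's formula gives the first claim in i). The function
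\[
\widetilde f:=\prod_{j,l}(1-c_{j,l}^2g_j^2)
\]
is a multiple of $f_0$, and $\log^+|\widetilde f|\leq\sum_jm_j\log(1+|g_j|^2)$. If $\sum_jm_jI_j<\infty$, the Poisson integrals of the terms add up to a harmonic majorant. This proves i).

For ii), let $f\in N(D)$ have divisor $Z$. Since $D$ is simply connected, $f=f_0e^F$ with $F$ holomorphic. We have $f(0)\neq0$, and $\log^+|f|$ has a harmonic majorant. Hence $\int_{bD}\big|\log|f(r\zeta)|\big|\,d\sigma(\zeta)$ is bounded for $r<1$.

Fix $j$, and write $g:=g_j$ and $m:=m_j$. Let $\Pi$ be the Fourier projection onto the character of the torus defined by $g$. It is a contraction on $L^1(bD,\sigma)$. We have $\Pi(\re F)=\frac m2\gamma g$ for some constant $\gamma\in\C$. Moreover,
\[
\Pi\big(\log|1-cg|\big)=\begin{cases}-\frac12cg&\text{where }|cg|\leq1,\\ -\frac12(c\overline g)^{-1}&\text{where }|cg|\geq1.\end{cases}
\]
The other factors of $f_0$ do not contribute, by the assumption on the exponents. Let $c_*\geq\frac12$ be the mean of the $c_{j,l}$. Then
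\[
\big|\Pi(\log|f|)\big|\geq\begin{cases}\frac m2|c_*-\gamma|\,|g|&\text{where }|g|\leq1,\\ \frac m2\big(|\gamma|-\frac18\big)|g|&\text{where }|g|\geq4.\end{cases}
\]
At least one of $|c_*-\gamma|$ and $|\gamma|-\frac18$ is $\geq\frac3{16}$. Integrating over $r\cdot bD$ and letting $r\to1$, we conclude that $mJ_j\lesssim1$.
\end{proof}

It remains to find monomials for which $J_j/I_j$ is unbounded. This happens when the $L^1$ mass of $g_j$ is spread evenly over many dyadic values of $|g_j|$.

\subsection{Proof of Theorem \ref{finite_thm}}

Put $x:=|z_1|^2$, $y:=|z_2|^2$, and $P:=x^4+xy^2+y^4+|z'|^2$, so that $|w|^2=1-P$ on $bD$. For a large integer $k$ let
\[
c:=k^{-5/16},\qquad g:=c^{-1}z_2^2w^k,\qquad e_k:=c^{-1}k^{2-n}.
\]
Denote by $I$ and $J$ the corresponding integrals. On $bD\cap\{P\leq\frac12\}$, the measure $\sigma$ is comparable to $dx\,dy\,d\lambda(z')$ times the angular measures. On the rest of $bD$, $|g|$ is exponentially small in $k$.

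On $bD$ we have $|g|^2\leq(y/c)^2e^{-kxy^2-k|z'|^2}$. Let
\[
\Psi(\tau):=\int_0^\infty\int_{\C^{n-3}}\log\big(1+\tau e^{-s-|\zeta|^2}\big)\,d\lambda(\zeta)\,ds.
\]
This function is $O(\tau)$ at $0$ and grows like a power of $\log\tau$ at infinity. Substituting $s=kxy^2$ and $\zeta=\sqrt k\,z'$, we obtain
\[
I\lesssim k^{2-n}\int_0^\infty\Psi(y^2/c^2)\frac{dy}{y^2}+c^{-2}2^{-k}\lesssim e_k.
\]

Next consider the part of $bD$ where
\[
k^{-3/8}\leq y\leq k^{-1/4},\qquad x\leq\frac1{ky^2},\qquad|z'|^2\leq\frac1k.
\]
There $P\leq4/k$, so $e^{-4}y/c\leq|g|\leq y/c$. The integral of $|g|$ over the portion where $y_1\leq y\leq y_2$ is therefore comparable to
\[
k^{3-n}\int_{y_1}^{y_2}\frac yc\,\frac{dy}{ky^2}=e_k\log\frac{y_2}{y_1}.
\]
We have $|g|\leq1$ for $y\in[k^{-3/8},c]$, and $|g|\geq4$ for $y\in[4e^4c,k^{-1/4}]$. Thus
\[
J\gtrsim e_k\log k.
\]

Choose a rapidly increasing sequence $k_j$ with $\varpi(k_j^{-2n})\leq4^{-j}\log k_j$. Let $g_j$ be the corresponding monomials, and let
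\[
m_j:=\Big\lceil\frac{2^j}{e_{k_j}\log k_j}\Big\rceil.
\]
Since $m_j$ grows at most polynomially in $k_j$, the series $\sum_jm_j|g_j|$ converges locally uniformly in $D$. We have $\sum_jm_jI_j<\infty$ and $m_jJ_j\gtrsim2^j$. So Lemma \ref{criterion_lem} gives (b) and (c).

For (a), note that the hypersurface $\{c_{j,l}g_j=1\}$ has degree $k_j+2$, so its area in $D$ is $\lesssim k_j$. We split it according to whether $\delta\geq k_j^{-2n}$, and use $s\varpi(s)\lesssim\sqrt s$ on the remaining part. This gives
\[
\int_{\{c_{j,l}g_j=1\}}\delta\,\varpi(\delta)\lesssim\varpi(k_j^{-2n})\,e_{k_j}+k_j^{1-n}\lesssim\varpi(k_j^{-2n})\,e_{k_j}.
\]
Summing over $l$ and $j$, we get $\int_Z\delta\,\varpi(\delta)\lesssim\sum_j2^{-j}<\infty$. \qed

\subsection{Proof of Theorem \ref{two_thm}}

Let $\chi$ be a smooth convex function on $\R$ with $\chi(s)=\max(s,0)$ for $|s|\geq1$. Put $x_j:=\exp(-4^j)$, and for a sequence of primes $k_j$ define
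\[
P(x):=\sum_{j\geq1}\frac2{k_j}\,\chi\Big(\log\frac x{x_j}\Big),\qquad D:=\{(z,w)\colon|w|^2+P(|z|^2)<1\}.
\]
We take the $k_j$ to increase so fast that $P(|z|^2)$ is smooth, $k_j\geq x_j^{-1}$, and $\sum_{i>j}2\cdot4^i/k_i\leq1/k_j$. Since $P$ is convex in $\log x$, nondecreasing and unbounded, $D$ is a smoothly bounded pseudoconvex complete Reinhardt domain, and $r\overline D\subset D$ for $r<1$.

Let $g_j:=x_j^{-1/2}w^{k_j}$ and $x:=|z|^2$. On $bD$ we have $|w|^{k_j}\leq e^{-k_jP(x)/2}\leq x_j/x$. Treating the region $P>\frac12$ as before, we get
\[
I_j\lesssim\int_0^\infty\log\Big(1+\frac{x_j}{x^2}\Big)dx+x_j^{-1}2^{-k_j}\lesssim x_j^{1/2}.
\]
For $ex_j\leq x\leq x_j^{1/4}/e$, the terms of $P$ with index smaller than $j$ vanish, and those with larger index add up to at most $1/k_j$. Also $k_jP(x)^2\lesssim1$ there. So $|g_j|\approx x_j^{1/2}/x$ in this range. Integrating on either side of $x=x_j^{1/2}$, we get $J_j\gtrsim4^jx_j^{1/2}$ for large $j$.

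With $m_j:=\lceil2^{-j}x_j^{-1/2}\rceil$, the series $\sum_jm_j|g_j|$ converges locally uniformly in $D$, $\sum_jm_jI_j<\infty$, and $m_jJ_j\to\infty$. Lemma \ref{criterion_lem} completes the proof. \qed

\end{document}
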